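\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb}

\title[Local alignment with large data]{Global smooth solutions of the Vlasov-Fokker-Planck equation with local alignment forces for large data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{remark}{Remark}[section]

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\mc}{\mathcal C}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\bl}{\mathbf L}
\newcommand{\bd}{\mathbf D}
\newcommand{\bq}{\begin{equation}}
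\newcommand{\eq}{\end{equation}}
\newcommand{\e}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\lal}{\langle}
\newcommand{\ral}{\rangle}
\newcommand{\jv}{\langle v\rangle}
\newcommand{\wh}{\widehat}
\newcommand{\mi}{\mathrm i}
\newcommand{\one}{\mathbf 1}
\newcommand{\ul}{\mathrm{ul}}
\newcommand{\loc}{\mathrm{loc}}

\begin{document}
\allowdisplaybreaks

\begin{abstract}
We solve the Cauchy problem for the Vlasov-Fokker-Planck equation with local alignment forces without any smallness assumption. In every dimension, a nonzero initial density lying below some Gaussian in the velocity generates a unique global solution, which is smooth and positive for positive times. The data may be discontinuous and may contain vacuum. If the entropy relative to the global Maxwellian is finite, the solution converges to that Maxwellian together with all its derivatives. The convergence is exponential on the torus. In the whole space of dimension $d\ge2$ it has the sharp rate $t^{-d/4}$ for integrable perturbations. The proof combines convex velocity moments, an Osgood estimate for the Hellinger distance, and a corrected test function which bounds the moments uniformly in time.
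\end{abstract}

\maketitle

\section{Introduction}
We study the kinetic flocking equation
\bq\label{eq_1}
\pa_tF+v\cdot\nabla_xF+\nabla_v\cdot((u_F-v)F)=\Delta_vF,\qquad F(x,v,0)=F_0(x,v),
\eq
for a particle density $F=F(x,v,t)\ge0$. Here $v\in\R^d$, and $x\in\Omega$, where $\Omega$ is $\R^d$ or $\T^d=\R^d/\mathbb Z^d$. The density, momentum and bulk velocity are
\[
\rho_F=\int_{\R^d}F\,dv,\qquad j_F=\int_{\R^d}vF\,dv,\qquad u_F=\frac{j_F}{\rho_F},
\]
with $u_F=0$ where $\rho_F=0$. Our aim is a theory of existence, uniqueness, regularity and large-time behavior for data of arbitrary size.

The force $u_F-v$ arises from the model of Motsch and Tadmor \cite{MT} when the communication weight shrinks to a Dirac mass. It is local in $x$ and does not change when $F$ is multiplied by a constant. A region containing very little mass can therefore produce a large and irregular force, and this is the main difficulty.

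Global weak solutions of flocking equations with this force were constructed by Karper, Mellet and Trivisa \cite{KMT}. Classical solutions were obtained by Choi \cite{Choi}, who followed the approach of Duan, Fornasier and Toscani \cite{DFT}. To describe his result, write
\[
F=M+\sqrt Mf,\qquad M(v)=(2\pi)^{-d/2}e^{-|v|^2/2}.
\]
If $d\ge3$, $s\ge2[d/2]+2$, and $f_0$ is \emph{small} in $H^s(\R^d\times\R^d)$, then there is a unique global solution. It satisfies $\|f(t)\|_{H^s}\le C(1+t)^{-d/4}$ if also $f_0\in L^2_v(L^1_x)$. On the torus the decay is exponential. For related models with a variable temperature there is a similar division between weak solutions for large data \cite{CG,CHY} and perturbative results \cite{LY,Song}.

Smooth solutions with large data are known for several neighboring equations. Shvydkoy \cite{Shv1,Shv2} proved regularization and exponential relaxation on the torus for a broad class of nonlocal alignment forces. His assumptions on the communication kernel exclude the Dirac mass. Imbert and Mouhot \cite{IM} and Anceschi and Zhu \cite{AZ} treated equations in which the collision frequency depends on $\rho_F$. They use a maximum principle for $F/M$, which is not available for \eqref{eq_1}. Golding and Henderson \cite{GH} constructed global smooth solutions of the Landau-Fermi-Dirac equation. Finally, \eqref{eq_1} is the forward equation of a conditional McKean-Vlasov process. The well-posedness theory of \cite{BJT} for such processes requires a bounded interaction, whereas here it is linear in $v$. To our knowledge, uniqueness, smoothness and rates of convergence for \eqref{eq_1} have not been established for large data.

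We now fix the notation. Functions on $\T^d$ are identified with periodic functions on $\R^d$. We write $\jv=(1+|v|^2)^{1/2}$, and $B(y,r)$ denotes a ball. The symbol $\nabla^k$ stands for the derivatives of order $k$ in $(x,v)$, and $\mc^r$ is the H\"older space of bounded functions. We set
\[
\|G\|_{L^p_\ul}=\sup_{z\in\R^{2d}}\|G\|_{L^p(B(z,1))},\qquad
\cM_q(t)=\sup_{x_0\in\R^d}\int_{B(x_0,1)}\int_{\R^d}\jv^qF(t)\,dvdx.
\]
The subscript $F$ is dropped when there is no ambiguity, and $c,C$ are positive constants which may change from line to line.

By a \emph{weak solution} we mean a function $F\in\mc([0,\infty);L^1_\loc)$ which satisfies \eqref{eq_1} in distributions and has the following property: for each $T>0$ there are $A_T,\alpha_T>0$ such that
\bq\label{gauss}
0\le F(x,v,t)\le A_Te^{-\alpha_T|v|^2}\qquad\mbox{for }0\le t\le T.
\eq
The product $uF$ is locally integrable because $\rho|u|\le\int|v|F\,dv$.

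\begin{theorem}\label{thm_1}
Let $d\ge1$, and let $F_0\not\equiv0$ be measurable with $0\le F_0\le Ae^{-\alpha|v|^2}$ for some $A,\alpha>0$. Then \eqref{eq_1} has exactly one weak solution. It is of class $\mc^\infty$ and strictly positive for $t>0$.
\end{theorem}

The relative entropy of $F$ is
\[
\cH(t)=\int_{\Omega\times\R^d}\Big(F\log\frac FM-F+M\Big)\,dxdv.
\]

\begin{theorem}\label{thm_2}
Let $F$ be the solution of Theorem \ref{thm_1}. If $\Omega=\R^d$, assume that $\cH(0)<\infty$. If $\Omega=\T^d$, assume that $F_0$ has total mass $1$ and total momentum $0$. Then the following holds for some $T_0>0$ and all integers $k,n,s\ge0$.

(i) We have $\inf_{x\in\Omega,\,t\ge t_0}\rho(x,t)>0$ for every $t_0>0$, and
\[
\lim_{t\to\infty}\|\jv^n\nabla^k(F(t)-M)\|_{L^\infty}=0,\qquad\sup_{t\ge T_0}\|f(t)\|_{H^s}<\infty.
\]

(ii) If $\Omega=\T^d$, then $\|f(t)\|_{H^s}\le C_se^{-\lambda t}$ for $t\ge T_0$, with $\lambda>0$ independent of $s$.

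(iii) If $\Omega=\R^d$, $d\ge2$, and $e^{\alpha'|v|^2}(F_0-M)\in L^1$ for some $\alpha'>0$, then
\[
\|f(t)\|_{H^s}\le C_s\,t^{-d/4}\qquad\mbox{for }t\ge T_0.
\]
If moreover $\iint(1,v)(F_0-M)\,dxdv\ne0$, then $\|f(t)\|_{L^2}\ge c\,t^{-d/4}$ for all large $t$.
\end{theorem}

The normalization on the torus is no restriction, since \eqref{eq_1} is invariant under $F\mapsto cF$ and under Galilean transformations. For data without vacuum we also obtain continuity in $H^s$ up to $t=0$. Thus the existence and decay statements of \cite{Choi} hold with smallness replaced by positivity of the initial density.

\begin{corollary}\label{cor}
Let $\Omega=\R^d$ and let $s>d$ be an integer. Suppose that $f_0\in H^s$, $F_0=M+\sqrt Mf_0\ge0$ and $\inf\rho_{F_0}>0$. Then $f\in\mc([0,\infty);H^s)$ and $\sup_{t\ge0}\|f(t)\|_{H^s}<\infty$. If $d\ge2$ and $f_0\in L^2_v(L^1_x)$, then $\|f(t)\|_{H^s}\le C(1+t)^{-d/4}$ for all $t\ge0$.
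\end{corollary}

\begin{remark}\label{rmk_data}
Every $f_0\in H^s$ with $s>d$ and $F_0\ge0$ is covered by Theorems \ref{thm_1} and \ref{thm_2}, with or without vacuum. Indeed, $H^s(\R^{2d})\subset L^\infty$ gives $F_0\le C\sqrt M$, and $\cH(0)\le\|f_0\|_{L^2}^2$. The condition $f_0\in L^2_v(L^1_x)$ implies the integrability hypothesis in (iii) with $\alpha'=1/8$.
\end{remark}

\begin{remark}
One step in the proof of Theorem \ref{thm_2} is a compactness argument. The constants in that theorem therefore depend on the solution and are not explicit, unlike those of \cite{Choi} for small data. For $\Omega=\R$ we prove the convergence in (i), but no rate.
\end{remark}

The proof starts from the observation that, for a convex function $\phi(v)$,
\bq\label{convex}
\int_{\R^d}F\,(v-u)\cdot\nabla_v\phi(v)\,dv=\int_{\R^d}F\,(v-u)\cdot\big(\nabla_v\phi(v)-\nabla_v\phi(u)\big)\,dv\ge0.
\eq
This propagates Gaussian moments with no information on $\rho$, and a moment of high order makes $F$ bounded and H\"older continuous. It follows that $|u|^2\le C\log(C/\rho)$. This logarithmic bound is enough to fill the vacuum. It also gives uniqueness by an Osgood argument in the spirit of Yudovich \cite{Yud}. Positivity under exponential integrability of the drift is known for parabolic equations \cite{BRS}; here we obtain it from a supersolution.

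The moment bounds given by \eqref{convex} grow with time, because a thin stream of fast particles may dominate $u$ in a region of low density and escape friction there. The central step is to exclude this. A compactness argument of classical type \cite{Des} shows that the set where $u$ is large eventually has small measure in every unit ball. We then correct the test function by the solution of a backward Kolmogorov equation, an idea reminiscent of Zvonkin's transformation \cite{Zvo}. The errors so created are absorbed by the right-hand side of \eqref{convex}. Once $F-M$ is uniformly small, the rates follow from a compensating functional as in \cite{Kawa,DFT,Choi} and from Fourier splitting \cite{Sch}. We build the functional on the entropy, since $\|f\|_{L^2}$ need not be small.

Section \ref{sec_pre} contains linear estimates and two regularity lemmas. Theorem \ref{thm_1} is proved in Section \ref{sec_ex}. In Section \ref{sec_apri} we derive the bounds which are uniform in time. Section \ref{sec_lt} completes the proofs of Theorem \ref{thm_2} and Corollary \ref{cor}. The linear estimates are verified in Appendix \ref{app}.

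\section{Preliminaries}\label{sec_pre}
\subsection{The linear Fokker-Planck flow}
Set
\[
\cA G=\pa_tG+v\cdot\nabla_xG-\Delta_vG-\nabla_v\cdot(vG),\qquad\cK\phi=\pa_t\phi+v\cdot\nabla_x\phi+\Delta_v\phi.
\]
Then \eqref{eq_1} reads $\cA F=-\nabla_v\cdot(uF)$, and $\cA M=0$. If $\cA F=-\nabla_v\cdot(wF)$ with $w=w(x,t)$, then for admissible test functions $\phi$,
\bq\label{test}
\frac d{dt}\iint F\phi\,dxdv=\iint F\big(\cK\phi+(w-v)\cdot\nabla_v\phi\big)\,dxdv.
\eq

Let $S_t$ be the solution operator of $\cA G=0$. It commutes with translations in $x$, and its kernel is a strictly positive Gaussian. Let $G\in\mc([s,t];L^1_\loc)$ be bounded and satisfy $\cA G=\nabla_v\cdot E+E'$, with $E,E'$ bounded in $L^1_\ul$. Testing against the solutions of the adjoint equation, which are Schwartz functions, gives Duhamel's formula
\bq\label{duh}
G(t)=S_{t-s}G(s)+\int_s^tS_{t-\tau}\big(\nabla_v\cdot E+E'\big)(\tau)\,d\tau.
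\eq
In the same way, $\cA G\ge0$ implies $G(t)\ge S_{t-s}G(s)$.

For $\theta\ge3/2$ we define
\[
m_\theta(v)=e^{|v|^2/(2\theta)},\qquad\|G\|_{X^k_{p,\theta}}=\sum_{l\le k}\|m_\theta\nabla^lG\|_{L^p(\Omega\times\R^d)},\qquad\theta_t=\tfrac32+(\theta-\tfrac32)e^{-2t}.
\]
Note that $\theta_t\le\theta$ and $(\theta_s)_t=\theta_{s+t}$.

\begin{proposition}\label{prop_lin}
Let $0<t\le1$, $i\in\{0,1\}$ and $1\le p\le\infty$.

(i) For $0\le r\le1$,
\[
\|S_t\nabla_v^iG\|_{\mc^r}\le Ct^{-\frac i2-\frac{3r}2-\frac{2d}p}\|G\|_{L^p_\ul},\qquad\|S_t\nabla_v^iG\|_{L^1_\ul}\le Ct^{-\frac i2}\|G\|_{L^1_\ul}.
\]

(ii) If $r>0$ and $r,r+\frac14$ are not integers, then $\|S_t\nabla_v^iG\|_{\mc^{r+1/4}}\le Ct^{-\frac i2-\frac38}\|G\|_{\mc^r}$.

(iii) For integers $k,l\ge0$ and $\theta\ge3/2$,
\[
\|S_t\nabla_v^iG\|_{X^{k+l}_{p,\theta_t}}\le Ct^{-\frac i2-\frac{3l}2}\|G\|_{X^k_{p,\theta}}.
\]
\end{proposition}
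The proof is given in Appendix \ref{app}.

\subsection{Technical lemmas}
\begin{lemma}\label{lem_el}
(i) If $0\le g(v)\le Ae^{-\alpha|v|^2}$ and $\rho=\int g\,dv>0$, then
\[
\int_{\R^d}\jv^2g\,dv\le C\rho\log(C_*/\rho),
\]
where $C$ and $C_*\ge e\rho$ depend only on $A,\alpha,d$.

(ii) If $\|g\|_{\mc^{1/6}(\R^n)}\le L$, then $|g(z)|\le C(L,n)\|g\|_{L^1(B(z,1))}^{1/(6n+1)}$ for every $z\in\R^n$.
\end{lemma}
\begin{proof}
By Jensen's inequality, $\exp\big(\frac\alpha{2\rho}\int|v|^2g\big)\le\rho^{-1}\int e^{\alpha|v|^2/2}g\le C_*/\rho$. This gives (i). For (ii), note that $|g|\ge|g(z)|/2$ on the ball about $z$ of radius $(|g(z)|/2L)^6$.
\end{proof}

The next lemma shows that one velocity moment controls the H\"older norm, whatever the density may be.

\begin{lemma}\label{lem_hol}
Let $q=16d$. Let $F\in\mc([0,T];L^1_\loc)$ be a bounded nonnegative solution of $\cA F=-\nabla_v\cdot(wF)$, where $w=w(x,t)$ satisfies $|w|\le|u_F|$. Suppose that $N=\|F(0)\|_{L^\infty}+\sup_{[0,T]}\cM_q$ is finite. Then, with $C$ depending only on $d$,
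\[
\|F(t)-S_tF(0)\|_{\mc^{1/6}}\le CN\quad\mbox{for }t\le1,\qquad\|F(t)\|_{\mc^{1/6}}\le CN\quad\mbox{for }t\ge1.
\]
\end{lemma}
\begin{proof}
Let $\Lambda=\sup_{[0,T]}\|F\|_{L^\infty}$. Jensen's inequality gives $\int|w|^qF\,dv\le\rho|u|^q\le\int|v|^qF\,dv$, and hence $\|wF\|_{L^q_\ul}\le\Lambda^{1-1/q}N^{1/q}$. We use \eqref{duh} with $s=(t-1)_+$ and Proposition \ref{prop_lin}(i). Since $\frac12+\frac14+\frac{2d}q=\frac78<1$, we get
\[
\|F(t)-S_{t-s}F(s)\|_{\mc^{1/6}}\le C\Lambda^{1-1/q}N^{1/q}.
\]
Also $\|S_tF(0)\|_{L^\infty}\le CN$ for $t\le1$, and $\|S_1F(t-1)\|_{\mc^{1/6}}\le C\|F(t-1)\|_{L^1_\ul}\le CN$ for $t\ge1$. Thus $\Lambda\le CN+C\Lambda^{1-1/q}N^{1/q}$. It follows that $\Lambda\le CN$, and the lemma is proved.
\end{proof}

In particular, a weak solution is bounded in $\mc^{1/6}$ on compact subintervals of $(0,\infty)$. Being continuous in time with values in $L^1_\loc$, it is jointly continuous for $t>0$.

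\begin{lemma}\label{lem_reg}
Let $F$ be a weak solution and let $Z=B(x_0,1)\times(t_1,t_2)$ with $0<t_1<t_2\le t_1+1$. Suppose that for $(x,t)\in Z$,
\[
\rho\ge c_0>0,\qquad\|F(t)\|_{\mc^{1/6}}\le C_0,\qquad F\le C_n\jv^{-n}\quad\mbox{for all }n\ge1.
\]
Then $F$ is smooth on $Z\times\R^d$. On $Z'\times\R^d$, where $Z'\Subset Z$, each function $\jv^n\nabla^kF$ is bounded by a constant depending only on $d,k,n$, the constants above, and the distance from $Z'$ to $\pa Z$.
\end{lemma}
\begin{proof}
Suppose that $F$ is bounded in $\mc^r$ in the variables $(x,v)$, uniformly in $t$, over some subcylinder. We interpolate this with the decay of $F$ on small balls. For every $r'<r$ and every $n$, it follows that $\jv^nF$ is bounded in $\mc^{r'}$ over any smaller cylinder. The same is then true of $\rho$, $j$ and $u$. For a cutoff function $\chi(x,t)$ supported in that smaller cylinder,
\[
\cA(\chi F)=-\nabla_v\cdot(\chi uF)+(\pa_t\chi+v\cdot\nabla_x\chi)F.
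\]
By \eqref{duh} and Proposition \ref{prop_lin}(ii), $\chi F$ is bounded in $\mc^{r'+1/4}$, where we choose $r'$ so that $r'$ and $r'+1/4$ are not integers. Starting from $r=1/6$, we reach any exponent in finitely many steps. The time derivatives are obtained from the equation.
\end{proof}

\section{Global existence and uniqueness}\label{sec_ex}
In this section we prove Theorem \ref{thm_1}, which follows from the three propositions below. We may take $\Omega=\R^d$, since periodicity is preserved by uniqueness.

\subsection{Construction of a weak solution}
\begin{proposition}
Under the assumptions of Theorem \ref{thm_1}, a weak solution exists.
\end{proposition}
\begin{proof}
Fix $\theta\ge3/2$ with $F_0\in X^0_{\infty,\theta}$. As in \cite{KMT}, we truncate the bulk velocity. Consider
\[
\cA F_n=-\nabla_v\cdot(w_nF_n),\qquad F_n(0)=F_0,\qquad w_n=\frac{j_{F_n}}{\rho_{|F_n|}+(1+|j_{F_n}|)/n}.
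\]
We have $|w_n|\le n$, and the map $F_n\mapsto w_n$ is Lipschitz from $X^0_{\infty,\theta}$ to $L^\infty$. So $F_n\mapsto w_nF_n$ is Lipschitz on bounded subsets of $X^0_{\infty,\theta}$ and has linear growth. By Proposition \ref{prop_lin}(iii), the contraction principle applied to \eqref{duh} gives a global solution $F_n\in L^\infty_\loc([0,\infty);X^0_{\infty,\theta})$. It is nonnegative by the maximum principle for the linear equation with the bounded drift $w_n$. In particular, $|w_n|\le|u_{F_n}|$.

We use \eqref{test} with
\[
\phi=e^{-\lal x-x_0\ral+\beta(t)|v|^2},\qquad\beta'=-5\beta^2,\quad\beta(0)=\frac1{4\theta}.
\]
This function is convex in $v$ and increasing in $|v|$. By Jensen's inequality,
\[
\int F_n(w_n-v)\cdot\nabla_v\phi\,dv\le\rho_{F_n}\phi(w_n)-\int F_n\phi\,dv\le\rho_{F_n}\phi(u_{F_n})-\int F_n\phi\,dv\le0.
\]
Moreover, $\cK\phi\le(-\beta^2|v|^2+|v|+2d\beta)\phi\le C_T\phi$ on $[0,T]$. Gronwall's lemma gives
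\bq\label{gmom}
\sup_{t\le T}\ \sup_{x_0}\int_{B(x_0,1)}\int_{\R^d}e^{\beta(T)|v|^2}F_n\,dvdx\le C_T,
\eq
with $C_T$ independent of $n$.

By \eqref{gmom} and Lemma \ref{lem_hol}, the functions $R_n(t)=F_n(t)-S_tF_0$ are bounded in $\mc^{1/6}$ on $[0,T]$, uniformly in $n$. Proposition \ref{prop_lin}(iii) gives $0\le S_tF_0\le C_T/m_\theta$. We apply Lemma \ref{lem_el}(ii) to $R_n$ and use \eqref{gmom}. This shows that $F_n$ satisfies \eqref{gauss} with constants independent of $n$.

The equation bounds $\pa_tR_n$ in the sense of distributions, so the $R_n$ are also equicontinuous in time. A subsequence converges locally uniformly. Let $F$ be the corresponding limit of $F_n$. Then $\rho_{F_n}\to\rho_F$ and $j_{F_n}\to j_F$ pointwise for $t>0$. Where $\rho_F>0$ we have $w_n\to u_F$. Where $\rho_F=0$ we have $\int|w_n|F_n\,dv\le|j_{F_n}|\to0$. Since $|j_{F_n}|\le C_T$, dominated convergence gives $w_nF_n\to u_FF$ in $L^1_\loc$. Hence $F$ is a weak solution.
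\end{proof}

\subsection{Positivity and smoothness}
\begin{proposition}\label{prop_pos}
Let $F$ be a weak solution with $F_0\not\equiv0$. For $0<t_0<T$ there are $c,\gamma>0$ such that
\bq\label{lower}
F(t)^\gamma\ge c\,S_{t-t_0}F(t_0)\qquad\mbox{for }t_0\le t\le T.
\eq
In particular, $F$ is positive and smooth for $t>0$.
\end{proposition}
\begin{proof}
We work on $[t_0,T]$. Let $G$ be a positive constant multiple of $F$ with $G\le1/e$. Lemma \ref{lem_el}(i) gives $|u|^2\le C\log(C_*/\rho)$. Lemma \ref{lem_el}(ii), applied in the variable $v$, gives $F\le C\rho^{1/(6d+1)}$. Hence, for some $K>0$,
\bq\label{ulog}
|u|^2\le K\log(1/G)\qquad\mbox{on }\{G>0\}.
\eq
We claim that
\bq\label{super}
(\cA+d)\,G^{\gamma(t)}\ge0,\qquad\mbox{where }\gamma(t)=\tfrac12e^{-K(t-t_0)}.
\eq

Both $G$ and $uG$ belong to $L^2_\loc$. Mollifying the equation $\cA G=-\nabla_v\cdot(uG)$, with the commutator lemma of \cite{DL} for the linear transport terms, gives $\nabla_vG\in L^2_\loc$ and the usual chain rule. For a function $\beta(t,s)$ which is $\mc^1$ in $t$ and $\mc^{1,1}$ in $s$, with primes denoting derivatives in $s$, this rule reads
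\bq\label{chain}
(\cA+d)\beta(t,G)=\pa_t\beta+dG\beta'-\beta''|\nabla_vG|^2-\nabla_v\cdot\big(u(\beta(t,G)-\beta(t,0))\big).
\eq
The last term is first obtained in the form $-\nabla_v\cdot(\beta'uG)+\beta''Gu\cdot\nabla_vG$. The two forms agree because $u$ does not depend on $v$.

We take $\beta=s^{\gamma(t)}$ for $s\ge\e$, continued by its tangent line for $s\le\e$. Then
\[
\nabla_v\cdot\big(u(\beta(t,G)-\beta(t,0))\big)=\one_{\{G>\e\}}\gamma G^{\gamma-1}u\cdot\nabla_vG+\nabla_v\cdot E_\e,\qquad E_\e=\gamma\e^{\gamma-1}u\min\{G,\e\}.
\]
By \eqref{ulog}, $|E_\e|\le C\e^{\gamma(T)}|\log\e|^{1/2}$. On $\{G\le\e\}$ we have $|\pa_t\beta|\le C\e^{\gamma(T)}|\log\e|$. On $\{G>\e\}$, since $\gamma\le1/2$,
\begin{align*}
\pa_t\beta-\beta''|\nabla_vG|^2-\gamma G^{\gamma-1}u\cdot\nabla_vG
&=\gamma G^\gamma\Big(K\log\frac1G+(1-\gamma)|\nabla_v\log G|^2-u\cdot\nabla_v\log G\Big)\\
&\ge\gamma G^\gamma\Big(K\log\frac1G-\frac{|u|^2}2\Big)\ge0.
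\end{align*}
Since also $G\beta'\ge0$, letting $\e\to0$ in \eqref{chain} proves \eqref{super}. Consequently,
\[
G(t)^{\gamma(T)}\ge G(t)^{\gamma(t)}\ge e^{-d(t-t_0)}S_{t-t_0}\big(G(t_0)^{1/2}\big)\ge e^{-d(t-t_0)}S_{t-t_0}G(t_0).
\]
This is \eqref{lower}. For all small $t_0$ we have $F(t_0)\not\equiv0$, so $F>0$ for $t>0$. The continuous function $\rho$ is then locally bounded below, and Lemma \ref{lem_reg} gives the smoothness.
\end{proof}

\subsection{Uniqueness}
\begin{proposition}\label{prop_uni}
Let $F$ and $G$ be weak solutions with nonzero initial data. Let $\chi(x)$ be the probability density proportional to $e^{-\lal x\ral}$, and set $y(t)=\iint(\sqrt F-\sqrt G)^2\chi\,dxdv$. Then
\[
y(t)\le C\,y(0)^{\exp(-Ct)}\qquad\mbox{for }0\le t\le T,
\]
where $C$ depends only on $d$ and the constants in \eqref{gauss} for $F$ and $G$.
\end{proposition}
\begin{proof}
Both solutions are smooth and positive for $t>0$. Put $R=\sqrt{FG}$, $\ell=\log(F/G)$ and $\delta=u_F-u_G$. A direct computation gives
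\[
\cA R+\frac{u_F+u_G}2\cdot\nabla_vR=\frac R4\big(|\nabla_v\ell|^2-\delta\cdot\nabla_v\ell\big)\ge-\frac R{16}|\delta|^2.
\]
Let $h=F+G-2R$, $\eta=\int h\,dv$ and $\sigma=\sqrt{\rho_F\rho_G}$. Since $\int R\,dv\le\sigma$, integration in $v$ gives
\bq\label{hel}
\pa_t\eta+\nabla_x\cdot\int vh\,dv\le\frac18\sigma|\delta|^2
\eq
in distributions.

Let $p_F=\sqrt{F/\rho_F}$, $p_G=\sqrt{G/\rho_G}$ and $\eta'=\sigma\|p_F-p_G\|_{L^2_v}^2$. Then $\eta=(\sqrt{\rho_F}-\sqrt{\rho_G})^2+\eta'$, so $\eta'\le\min\{\eta,2\sigma\}$. We have $\delta=\int v(p_F^2-p_G^2)\,dv$. The Cauchy-Schwarz inequality and Lemma \ref{lem_el}(i) yield, for a large enough $C_*$,
\[
\sigma|\delta|^2\le2\eta'\int|v|^2(p_F^2+p_G^2)\,dv\le C\eta'\log\frac{C_*}{2\sigma}\le C\eta'\log\frac{C_*}{\eta'}\le C\eta\log\frac{C_*}\eta.
\]
Since $0\le h\le F+G$, the same lemma gives $\int|v|h\,dv\le C\eta\log(C_*/\eta)$.

We multiply \eqref{hel} by $\chi$ and use $|\nabla_x\chi|\le\chi$. The function $s\log(C_*/s)$ is concave, so Jensen's inequality gives $y'\le Cy\log(C_*/y)$. As $y$ is continuous on $[0,T]$, Osgood's lemma implies $y(t)\le C_*(y(0)/C_*)^{\exp(-Ct)}$.
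\end{proof}

The last two proofs apply equally to solutions defined only on a finite time interval.

\section{A priori estimates}\label{sec_apri}
From now on $F$ satisfies the assumptions of Theorem \ref{thm_2}. On the torus, total mass and total momentum are conserved, and $\cH(0)<\infty$ automatically.

\subsection{Entropy estimates}
Let $M_u(v)=M(v-u)$, and define the entropy dissipation
\[
\cD(t)=\int_{\Omega\times\R^d}F\,|\nabla_v\log F+v-u|^2\,dxdv.
\]
The Gaussian logarithmic Sobolev inequality \cite{Gross}, applied for each $x$, gives the second inequality in
\bq\label{lsi}
\iint\big(\sqrt F-\sqrt{\rho M_u}\big)^2\,dxdv\le\iint F\log\frac F{\rho M_u}\,dxdv\le\frac12\cD.
\eq
The first follows from $(\sqrt s-1)^2\le s\log s-s+1$.

\begin{lemma}\label{lem_ent}
For $0\le s\le t$ we have $\cH(t)+\int_s^t\cD\,d\tau\le\cH(s)$. Moreover,
\bq\label{ent2}
\int_\Omega(\sqrt\rho-1)^2\,dx\le\iint(\sqrt F-\sqrt M)^2\,dxdv\le\cH(t),\qquad\sup_{t\ge0}\cM_2(t)<\infty.
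\eq
On every compact subinterval of $(0,\infty)$, the functions $1/\rho$, $\nabla^ku$ and $\jv^n\nabla^kF$ are bounded uniformly in $(x,v)$.
\end{lemma}
\begin{proof}
Let $h=F\log(F/M)-F+M$. By \eqref{gauss}, $0\le h\le Ce^{-c|v|^2}$ on bounded time intervals, and $h\in\mc([0,\infty);L^1_\loc)$. For $t>0$,
\[
\cA h+\nabla_v\cdot(u(h-M))=-F|\nabla_v\log F+v|^2+u\cdot vF.
\]
We integrate in $v$ with a cutoff and use $\int(\nabla_vF+vF)\,dv=\rho u$. This gives
\[
\pa_t\int h\,dv+\nabla_x\cdot\int vh\,dv=-\int F|\nabla_v\log F+v-u|^2\,dv.
\]
On $\T^d$ it remains to integrate in $x$. On $\R^d$, let $\cH_R$ and $\cD_R$ be the entropy and the dissipation with the weight $e^{-\lal x\ral/R}$. Since $\int|v|h\,dv\le\sqrt R\int h\,dv+Ce^{-cR}$, we have
\[
\cH_R'+\cD_R\le R^{-1/2}\cH_R+CR^{d-1}e^{-cR}.
\]
The entropy inequality follows from Gronwall's lemma on letting $R\to\infty$.

The first part of \eqref{ent2} follows from the Cauchy-Schwarz inequality and the elementary inequality used in \eqref{lsi}. The second follows from Young's inequality $\frac14\jv^2F\le h+Me^{\jv^2/4}$.

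By \eqref{ent2}, the set $\{x\in\Omega:\rho<1/2\}$ has measure at most $C\cH(0)$. Given $t_0>0$, this and \eqref{gauss} provide $R$ such that $F(t_0)$ has mass at least $1$ in $B(x_0,R)\times B(0,R)$ for every $x_0$. On the torus the same follows from the conservation of mass. Hence $S_{t-t_0}F(t_0)\ge c$ for $|v|\le1$ and $2t_0\le t\le T$. By \eqref{lower}, $\rho$ is bounded below on $[2t_0,T]$. The remaining bounds follow from Lemma \ref{lem_reg}.
\end{proof}

\begin{lemma}\label{lem_loc}
We have
\[
\lim_{t\to\infty}\ \sup_{x_0}\int_{B(x_0,1)}\int_{\R^d}\jv\,|F(t)-M|\,dvdx=0.
\]
\end{lemma}
\begin{proof}
Let $t_n\to\infty$ and $x_n\in\R^d$, and put $F_n(x,v,t)=F(x+x_n,v,t+t_n)$ for $0\le t\le1$. By \eqref{ent2}, $F$ and $uF$ are bounded in $L^1_\ul$ uniformly in time. Thus \eqref{duh} and Proposition \ref{prop_lin}(i) give, for $0<\tau\le1\le t$,
\[
\|F(t)-S_\tau F(t-\tau)\|_{L^1_\ul}\le C\sqrt\tau,\qquad\|S_\tau F(t-\tau)\|_{\mc^1}\le C_\tau.
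\]
So all the functions $F_n(t)$ lie in a compact subset of $L^1_\loc$. By the equation, they are equicontinuous in $t$ as distributions. A subsequence therefore converges to some $F_*$ in $\mc([0,1];L^1_\loc)$. Because $\cM_2$ is bounded, the convergence holds in $L^1(B(0,R)\times\R^d;\jv\,dxdv)$ for every $R$. It suffices to show that $F_*(0)=M$.

We have $\int_{t_n}^{t_n+1}\cD\,dt\to0$. It follows that $\nabla_vF_n+(v-u_{F_n})F_n\to0$ in $L^1_\loc$, so that $F_*$ solves the free transport equation. By \eqref{lsi}, $F_*(t)=\rho_*M_{u_*}$ for almost every $t$, where $\rho_*,u_*$ are the density and bulk velocity of $F_*$. Fix two such times $s<t$. Then
\bq\label{rigid}
\frac{F_*}M\Big(x,\frac{x-y}{t-s},t\Big)=\frac{F_*}M\Big(y,\frac{x-y}{t-s},s\Big)\qquad\mbox{for almost every }(x,y).
\eq
In particular, $\rho_*(x,t)>0$ if and only if $\rho_*(y,s)>0$, for almost every $(x,y)$. On $\R^d$, Fatou's lemma shows that $F_*(s)$ has finite relative entropy. On $\T^d$, it has mass $1$ and momentum $0$. In either case $F_*(s)\not\equiv0$, so both densities are positive almost everywhere.

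The logarithm of the left-hand side of \eqref{rigid} is affine in $y$ for fixed $x$. The logarithm of the right-hand side is affine in $x$ for fixed $y$. Their common value is therefore a polynomial, and $F_*(s)=Me^P$ with a polynomial $P(x,v)$. On $\R^d$ we have $\int(e^{P/2}-1)^2\,dx<\infty$ for almost every $v$, which forces $P=0$. On $\T^d$, periodicity makes $P$ independent of $x$, and the mass and momentum then give $F_*(s)=M$. By free transport, $F_*(0)=M$.
\end{proof}

\subsection{Moment estimates}
The following proposition is the key to the large-time behavior.

\begin{proposition}\label{prop_mom}
For every $q\ge16d$ we have $\sup_{t\ge0}\cM_q(t)<\infty$.
\end{proposition}
\begin{proof}
Fix $x_0\in\R^d$ and $T>1$. All constants below are independent of $x_0$ and $T$, and all integrals in $x$ are over $\R^d$.

\smallskip
$\diamond$ \emph{The convex weight.} For $t\le T$ set
\[
\kappa=|x-x_0|^2+(T-t)^3,\qquad\phi=\frac{\jv^{q+6d}}{(\jv^6+\kappa)^d},\qquad\mu=\frac\phi{\jv^2}.
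\]
Write $\phi=\Phi(r)$ with $r=\jv^2$. The logarithmic derivative $\lambda=r\Phi'/\Phi$ satisfies
\[
\lambda=\frac q2+\frac{3d\kappa}{r^3+\kappa},\qquad-\frac{9d}4\le r\lambda'\le0,\qquad\frac{r^2\Phi''}\Phi=\lambda(\lambda-1)+r\lambda'\ge0.
\]
Hence $\nabla_v^2\phi=2\Phi'I+4\Phi''v\otimes v\ge q\mu I$, and $|\nabla_v^2\phi|\le C\mu$.

Since $0\le\lambda-1\le C$, we have $\mu(v')\ge c\mu(v)$ whenever $|v'|\ge|v|/2$. The condition $|v'|\ge|v|/2$ holds on at least a quarter of the segment from $u$ to $v$, namely the quarter next to the endpoint of larger modulus. Integrating the Hessian along this segment, we obtain from \eqref{convex} that
\bq\label{diss}
\int F(v-u)\cdot\nabla_v\phi\,dv\ge c_0\int F\mu\,|v-u|^2\,dv.
\eq
Next,
\[
\frac{|\pa_t\phi|}\phi\le\frac{3d(T-t)^2}{\jv^6+\kappa}\le\frac{3d}{\jv^2},\qquad\frac{|v\cdot\nabla_x\phi|}\phi\le\frac{2d|v||x-x_0|}{\jv^6+\kappa}\le\frac{2d}{\jv^2}.
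\]
The same computations apply to $\mu$. Therefore
\bq\label{wts}
|\cK\phi|\le C_0\mu,\qquad|\cK\mu|+|\nabla_v\mu|\le C\mu.
\eq
By \eqref{test}, \eqref{diss} and \eqref{wts},
\bq\label{m1}
\frac d{dt}\iint F\phi\le\iint F\mu\,\big(C_0-c_0|v-u|^2\big).
\eq
For large $v$ the integrand can be positive only where $u$ is large as well. We now compensate for this region.

\smallskip
$\diamond$ \emph{The corrector.} Let $\zeta=\zeta_0(u(x,t))$, where $0\le\zeta_0\le1$ is smooth, $\zeta_0(u)=0$ for $|u|\le1$, and $\zeta_0(u)=1$ for $|u|\ge2$. Where $|u|>1$ we have $|j|+|\rho-1|\ge1$. So Lemma \ref{lem_loc} gives
\[
\delta(t):=\sup_{\tau\ge t}\ \sup_{y\in\R^d}\int_{B(y,1)}\zeta(x,\tau)\,dx\to0\qquad\mbox{as }t\to\infty.
\]
Let $\mathsf g_s(x)$ be the centered Gaussian density with covariance $\frac23s^3I$. For $1\le t\le T$ define
\[
\psi(x,v,t)=\int_0^{T-t}e^{-s}\big(\mathsf g_s*\zeta(\cdot,t+s)\big)(x+sv)\,ds\ge0.
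\]
By Lemma \ref{lem_ent}, $\psi$ is smooth with bounded derivatives in $(x,v)$. Since $\pa_s\mathsf g_s=s^2\Delta_x\mathsf g_s$, it satisfies
\[
\cK\psi=\psi-\zeta.
\]
For each $s>0$, the quantity
\[
\|\mathsf g_s*\zeta(\cdot,t+s)\|_{L^\infty}+s\|\nabla_x\mathsf g_s*\zeta(\cdot,t+s)\|_{L^\infty}
\]
is bounded both by $C(1+s^{-1/2})$ and by $C_s\delta(t)$. By dominated convergence, for every $\e>0$ there is $T_\e\ge1$, independent of $T$, such that $\psi+|\nabla_v\psi|\le\e$ for $T_\e\le t\le T$. For these times, \eqref{test} and \eqref{wts} give
\bq\label{m2}
\frac d{dt}\iint F\mu\psi\le\iint F\mu\,\big(-\zeta+C_1\e(1+|v-u|)\big).
\eq

\smallskip
$\diamond$ \emph{Conclusion.} Let $\Lambda=C_0+1$. Fix $\e$ so small that $\Lambda C_1\e(1+r)\le1+\frac{c_0}2r^2$ for all $r\ge0$. Adding \eqref{m1} to $\Lambda$ times \eqref{m2}, we find
\[
\frac d{dt}\iint F(\phi+\Lambda\mu\psi)\le\iint F\mu\,\Big(\Lambda(1-\zeta)-\frac{c_0}2|v-u|^2\Big).
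\]
The last bracket is positive only if $|u|<2$ and $|v|\le2+\sqrt{2\Lambda/c_0}$. For such $v$ we have $\mu\le C(1+\kappa)^{-d}$. Since $\cM_0$ is bounded,
\[
\frac d{dt}\iint F(\phi+\Lambda\mu\psi)\le C\int\frac{\rho\,dx}{(1+|x-x_0|^2+(T-t)^3)^d}\le\frac C{(1+(T-t)^3)^{d/2}}.
\]
The right-hand side has a bounded integral over $t<T$. At time $T_\e$ we use $\phi+\Lambda\mu\psi\le C\jv^{q+6d}(1+|x-x_0|^2)^{-d}$. At time $T$ we use $\phi\ge2^{-d}\jv^q$ for $x\in B(x_0,1)$. Thus
\[
\cM_q(T)\le C+C\cM_{q+6d}(T_\e)\qquad\mbox{for all }T>T_\e.
\]
All moments are bounded on $[0,T_\e]$ by \eqref{gauss}, and the proof is complete.
\end{proof}

\begin{proposition}\label{prop_unif}
For every $t_0>0$, the functions $1/\rho$, $\nabla^ku$ and $\jv^n\nabla^kF$ are bounded uniformly for $t\ge t_0$. Moreover, $\|\jv^n\nabla^k(F(t)-M)\|_{L^\infty}\to0$ as $t\to\infty$.
\end{proposition}
\begin{proof}
The constant in Lemma \ref{lem_hol} does not depend on $T$. So Proposition \ref{prop_mom} gives $\sup_{t\ge1}\|F(t)\|_{\mc^{1/6}}<\infty$. By Lemma \ref{lem_el}(ii), the moment bounds imply $F\le C_n\jv^{-n}$ for all $n$ and all $t\ge1$. In the same way, Lemma \ref{lem_loc} implies $\|F(t)-M\|_{L^\infty}\to0$. Hence $\rho\to1$ uniformly in $x$. Together with Lemma \ref{lem_ent}, this bounds $\rho$ from below on $[t_0,\infty)$. Lemma \ref{lem_reg} now gives the uniform bounds, and the convergence follows by interpolation.
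\end{proof}

\section{Proof of Theorem \ref{thm_2}}\label{sec_lt}
\subsection{Gaussian weights}
We first show that $f$ enters $H^s$ after a finite time. The difference $W=F-M$ solves
\[
\cA W=-\nabla_v\cdot(\cB(t)W),\qquad\cB(t)G:=uG+\frac M\rho\int_{\R^d}vG\,dv.
\]
We regard this as a linear equation for $W$. By Proposition \ref{prop_unif}, $\cB(t)$ is bounded on each $X^k_{p,\theta}$, uniformly for $t\ge t_0>0$ and for $\theta$ in compact subsets of $[3/2,\infty)$.

\begin{lemma}\label{lem_dy}
Let $p\in\{1,2\}$, $\theta\ge3/2$, $k\ge0$ and $0<t_0\le s<t\le s+1$. Then
\[
\|W(t)\|_{X^k_{p,\theta_{t-s}}}\le C(t-s)^{-3k/2}\|W(s)\|_{X^0_{p,\theta}},
\]
where $C$ is independent of $s$ and $t$.
\end{lemma}
\begin{proof}
Iterating \eqref{duh} gives $W(t)=\sum_{n\ge0}(-1)^nW_n$, where $W_0=S_{t-s}W(s)$ and
\[
W_n=\int_{s<s_1<\dots<s_n<t}S_{t-s_n}\nabla_v\cdot\cB(s_n)\cdots S_{s_2-s_1}\nabla_v\cdot\cB(s_1)S_{s_1-s}W(s)\,ds_1\cdots ds_n.
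\]
Indeed, the integral of $(t-s_n)^{-1/2}\cdots(s_2-s_1)^{-1/2}$ over this simplex is at most $C^n/\sqrt{n!}$. By \eqref{gauss}, $W$ is bounded on $[s,t]$ in $X^0_{\infty,\theta'}$ for some large $\theta'$. So the remainder of the iteration tends to zero in that space.

At each point of the simplex, one of the $n+1$ time increments is at least $(t-s)/(n+1)$. We apply Proposition \ref{prop_lin}(iii) with $l=k$ to the corresponding factor, and with $l=0$ to the others. This gives
\[
\|W_n\|_{X^k_{p,\theta_{t-s}}}\le\frac{C^{n+1}}{\sqrt{n!}}\Big(\frac{n+1}{t-s}\Big)^{3k/2}\|W(s)\|_{X^0_{p,\theta}},
\]
which is summable in $n$.
\end{proof}

Since $W^2\le2(F+M)(\sqrt F-\sqrt M)^2$, the bounds \eqref{gauss} and \eqref{ent2} give $W(1)\in X^0_{2,\theta}$ for some large $\theta$. Recall that $\theta_t\to3/2$ and that $f$ is a constant multiple of $m_2W$. Repeated use of Lemma \ref{lem_dy} therefore provides $T_0\ge2$ such that $W(t)\in X^k_{2,7/4}$ for all $k$, locally uniformly in $t\ge T_0-1$. For these times $\jv^nf\in H^k$ for all $k,n$, which justifies the computations below. The lemma with $\theta=2$ also gives
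\bq\label{smooth}
\|f(t)\|_{H^s}\le C_s\|f(t-1)\|_{L^2}\qquad\mbox{for }t\ge T_0.
\eq

\begin{lemma}\label{lem_l1}
Under the assumptions of Theorem \ref{thm_2}(iii), $\iint(1,v)W\,dxdv$ is constant in time. After enlarging $T_0$, we have $f(t)\in L^1_x(L^2_v)$ for $t\ge T_0$.
\end{lemma}
\begin{proof}
For $0\le t\le1$ write $uF=\cB_0W+E$, where
\[
\cB_0G=\one_{\{\rho\ge1/2\}}\frac F\rho\int vG\,dv,\qquad E=\one_{\{\rho<1/2\}}uF.
\]
Take $\theta$ large. Then $W(0)\in X^0_{1,\theta}$, $W$ is bounded in $X^0_{\infty,\theta}$, and $\cB_0$ is bounded on both spaces. Moreover,
\[
\int m_\theta|uF|\,dv\le\sqrt\rho\,|u|\Big(\int m_\theta^2F\,dv\Big)^{1/2}\le C.
\]
Since $\{\rho<1/2\}$ has bounded measure, $E$ is bounded in $X^0_{1,\theta}$. So \eqref{duh} has the form $W=W_*+\mathcal VW$, with
\[
W_*\in L^\infty(0,1;X^0_{1,\theta}),\qquad\mathcal VG(t)=-\int_0^tS_{t-\tau}\nabla_v\cdot(\cB_0G)(\tau)\,d\tau.
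\]
As in the last proof, $\mathcal V^n$ has norm at most $C^n/\sqrt{n!}$ on $L^\infty(0,1;X^0_{p,\theta})$ for $p=1,\infty$. Hence $W=\sum_n\mathcal V^nW_*$ is bounded in $X^0_{1,\theta}$ on $[0,1]$.

Lemma \ref{lem_dy} extends this bound to every finite time interval. The fluxes in the local conservation laws for mass and momentum are then integrable in $x$, which gives the first assertion. The same lemma gives $W(t)\in X^d_{1,7/4}$ for large $t$. The second assertion follows from the embedding $W^{d,1}(\R^d_v)\subset L^2(\R^d_v)$.
\end{proof}

\subsection{Macro-micro decomposition}
Put $a=\rho-1$, $b=j$ and $U=(a,b)$. Decompose
\[
f=(a+b\cdot v)\sqrt M+g,
\]
so that $g$ is orthogonal to $\sqrt M$ and $v\sqrt M$ in $L^2_v$. Let $\bd=\nabla_v+v/2$, and let $\bl=-\bd^*\cdot\bd=\Delta_v+\frac14(2d-|v|^2)$. Equation \eqref{eq_1} becomes
\bq\label{eq_f}
\pa_tf+v\cdot\nabla_xf=\bl f+\bd^*\cdot\big(u(\sqrt M+f)\big)=\bl g+\bd^*\cdot\Gamma,\qquad\Gamma:=u(f-a\sqrt M).
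\eq
The operator $-\bl$ has the eigenvalues $0,1,2,\dots$, and $g$ is orthogonal to the first two eigenspaces. Hence $\|\bd g\|_{L^2_v}^2\ge2\|g\|_{L^2_v}^2$. Also, $\bd f=b\sqrt M+\bd g$, and $\Gamma$ is orthogonal to $\sqrt M$.

We take the Fourier transform in $x$, with dual variable $\xi\in\R^d$ or $\xi\in2\pi\mathbb Z^d$. The measure $d\xi$ is normalized so that Plancherel's identity holds. Pairing \eqref{eq_f} with $\wh f$ gives
\bq\label{four}
\pa_t\|\wh f\|_{L^2_v}^2+2\|\wh g\|_{L^2_v}^2\le\|\wh\Gamma\|_{L^2_v}^2.
\eq

We shall use the moments
\[
\Theta_{il}=\int(v_iv_l-\delta_{il})F\,dv,\qquad Q_{ilm}=\int(v_iv_lv_m-\delta_{il}v_m-\delta_{im}v_l-\delta_{lm}v_i)F\,dv,
\]
and we set $\Pi=\Theta-\rho u\otimes u$. For a polynomial $P(v)$ and nonnegative functions $F,F'$,
\[
\Big|\int P(F-F')\,dv\Big|^2\le2\int P^2(F+F')\,dv\int(\sqrt F-\sqrt{F'})^2\,dv.
\]
Take $F'=M$ and $F'=\rho M_u$. By Proposition \ref{prop_unif}, \eqref{ent2} and \eqref{lsi}, we get for $t\ge1$
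\bq\label{macro}
\|U\|_{L^2}^2+\|\Theta\|_{L^2}^2\le C\cH,\qquad\|\Pi\|_{L^2}^2+\|Q-\rho u^{\otimes3}\|_{L^2}^2\le C\cD.
\eq
Moreover, \eqref{lsi} gives
\bq\label{split}
\cH=\iint F\log\frac F{\rho M_u}+\int\Big(\rho\log\rho-\rho+1+\frac{\rho|u|^2}2\Big)\le\frac12\cD+C\|U\|_{L^2}^2.
\eq

Let $y=\|f\|_{L^2}^2=\|U\|_{L^2}^2+\|g\|_{L^2}^2$. By Proposition \ref{prop_unif}, there is $T_1\ge T_0$ such that $\|u\|_{L^\infty}\le1$ for $t\ge T_1$. Then $\|\Gamma\|_{L^2}^2\le y$, and integrating \eqref{four} in $\xi$ yields
\bq\label{yH}
y'+y\le2\|U\|_{L^2}^2\le C\cH\qquad\mbox{for }t\ge T_1.
\eq
In particular, $y$ is bounded. In view of \eqref{smooth} and Proposition \ref{prop_unif}, this proves Theorem \ref{thm_2}(i).

For the rates we need the dissipation of $U$. Define
\[
\omega(\xi)=\frac{|\xi|^2}{1+|\xi|^2},\qquad[U]^2=\int\omega|\wh U|^2\,d\xi.
\]

\begin{lemma}\label{lem_lyap}
After enlarging $T_1$, there is a function $\cE(t)$ such that, for $t\ge T_1$,
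\[
\frac12\cH\le\cE\le2\cH,\qquad\cE'+c\big(\cD+[U]^2\big)\le0,
\]
the second inequality holding in distributions.
\end{lemma}
\begin{proof}
With summation over repeated indices, the moments of \eqref{eq_1} satisfy
\bq\label{fluid}
\begin{aligned}
&\pa_ta+\pa_ib_i=0,\qquad\pa_tb_i+\pa_ia+\pa_l\Theta_{il}=0,\\
&\pa_t\Theta_{il}+\pa_ib_l+\pa_lb_i+\pa_mQ_{ilm}=-2\Pi_{il}.
\end{aligned}
\eq
Define
\[
I=\frac1{1+|\xi|^2}\,\mathrm{Re}\Big(\mi\xi_l\wh b_i\,\overline{\wh\Theta_{il}}+\mi\xi_i\wh a\,\overline{\wh b_i}\Big),\qquad\cI=\int I\,d\xi.
\]
When we differentiate $I$ by means of \eqref{fluid}, the two terms $|\xi\cdot\wh b|^2$ cancel. We obtain
\[
\pa_tI+\omega|\wh U|^2\le\omega\big(2|\wh a||\wh\Theta|+|\wh\Theta|^2+|\wh b||\wh Q|\big)+2\sqrt\omega\,|\wh b||\wh\Pi|.
\]
Hence
\[
\cI'+\frac12[U]^2\le C\big([\Theta]^2+[Q]^2+\|\Pi\|_{L^2}^2\big).
\]
Let $J\ge0$ be the kernel of $(1-\Delta)^{-1}$ on $\R^d$. For any function $V(x)$,
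\[
[V]^2=\frac12\int_{\R^d}J(z)\|V(\cdot+z)-V\|_{L^2}^2\,dz\le\|V\|_{L^2}^2.
\]
The tensors $\rho u\otimes u$ and $\rho u^{\otimes3}$ are smooth functions of $U$ which vanish to second order at $U=0$. When $\|U\|_{L^\infty}$ is small, the last identity gives $[\rho u\otimes u]+[\rho u^{\otimes3}]\le C\|U\|_{L^\infty}[U]$. By \eqref{macro},
\[
\cI'+\frac12[U]^2\le C\cD+C\|U\|_{L^\infty}^2[U]^2,\qquad|\cI|\le C\cH.
\]
Since $\|U\|_{L^\infty}\to0$, the last term of the first inequality is absorbed for large $t$. By Lemma \ref{lem_ent}, $\cE=\cH+\nu\cI$ has the stated properties if $\nu>0$ is small.
\end{proof}

\subsection{Large-time behavior}
$\diamond$ \emph{The torus.} Here $\wh U(0,t)=0$, so $\|U\|_{L^2}\le C[U]$. By \eqref{split} and Lemma \ref{lem_lyap}, $\cE'+c\cE\le0$. Thus $\cH$ decays exponentially. By \eqref{yH} and \eqref{smooth}, so does $\|f\|_{H^s}$. This proves (ii).

\smallskip
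$\diamond$ \emph{The whole space: upper bound.} Set $Y(t)=1+\int_{T_1}^t\cE^2\,d\tau$. From \eqref{yH} and Young's inequality for convolutions we get $\int_{T_1}^ty^2\,d\tau\le CY(t)$. For every $\xi$,
\[
\|\wh\Gamma(\xi)\|_{L^2_v}\le\|u\|_{L^2}\|f\|_{L^2}\le Cy.
\]
So \eqref{four} and Lemma \ref{lem_l1} give, uniformly in $\xi$,
\bq\label{low}
\|\wh f(\xi,t)\|_{L^2_v}^2+\int_{T_1}^t\|\wh g(\xi,\tau)\|_{L^2_v}^2\,d\tau\le CY(t).
\eq
Splitting the frequencies at $|\xi|=r\le1$, we obtain $\|U\|_{L^2}^2\le2r^{-2}[U]^2+Cr^dY$. With \eqref{split} and Lemma \ref{lem_lyap}, this yields
\bq\label{fs}
\cE'+c_1r^2\cE\le Cr^{d+2}Y\qquad\mbox{for every choice of }r=r(t)\in(0,1].
\eq

We use \eqref{fs} twice, for large $t$. First take $c_1r^2=2/(t\log t)$. Since $d\ge2$ and $Y\le Ct$, we get $(\cE\log^2t)'\le C/t$, and so $\cE\le C/\log t$. Next take $c_1r^2=d/t$. Then $(t^d\cE)'\le Ct^{d/2-1}Y$. As $Y$ is increasing,
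\bq\label{EY}
\cE(t)\le Ct^{-d/2}Y(t).
\eq
The two bounds together give $Y'=\cE^2\le CY/(t\log t)$, so $Y$ grows at most like a power of $\log t$. By \eqref{EY}, $\cE^2$ is then integrable, which means that $Y$ is bounded. Hence $\cH\le Ct^{-d/2}$. The upper bound in (iii) follows from \eqref{yH} and \eqref{smooth}.

\smallskip
$\diamond$ \emph{The whole space: lower bound.} The first two equations in \eqref{fluid} would conserve $|\wh U|$ if $\Theta$ vanished. Since $|\wh\Theta|\le C\|\wh g\|_{L^2_v}$, we deduce from \eqref{low} that
\[
|\wh U(\xi,t)|\ge|\wh U(\xi,T_1)|-|\xi|\int_{T_1}^t|\wh\Theta(\xi,\tau)|\,d\tau\ge|\wh U(\xi,T_1)|-C|\xi|\sqrt t.
\]
By Lemma \ref{lem_l1}, $\wh U(\cdot,T_1)$ is continuous, and its value at $\xi=0$ is $\iint(1,v)(F_0-M)\,dxdv$. If this is nonzero, then $|\wh U(\xi,t)|\ge c$ for $|\xi|\le ct^{-1/2}$. Thus $y\ge\|U\|_{L^2}^2\ge ct^{-d/2}$, and Theorem \ref{thm_2} is proved. \qed

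\begin{proof}[Proof of Corollary \ref{cor}]
Consider the linear equation $\pa_tf+v\cdot\nabla_xf=\bl f+\bd^*\cdot G$. For $k\le s$, differentiating $k$ times and integrating by parts gives
\[
\frac12\frac d{dt}\|\nabla^kf\|_{L^2}^2+\frac14\|\nabla^kf\|_*^2\le C\big(\|f\|_{H^s}+\|G\|_{H^s}\big)\|\nabla^kf\|_*,
\]
where $\|h\|_*^2=\|\nabla_vh\|_{L^2}^2+\|\jv h\|_{L^2}^2$. Hence $\frac d{dt}\|f\|_{H^s}^2\le C\|f\|_{H^s}^2+C\|G\|_{H^s}^2$. By density, the linear equation is solvable in $\mc([0,T];H^s)$ for $f_0\in H^s$ and $G\in L^2(0,T;H^s)$.

The map $f\mapsto u(\sqrt M+f)$ is locally Lipschitz from the open set $\{f\in H^s:\inf\rho>0\}$ into $H^s$. The contraction principle thus gives a solution $f\in\mc([0,t_0];H^s)$ of \eqref{eq_f} for some $t_0>0$. Its drift $u$ is bounded, so $M+\sqrt Mf\ge0$ by the maximum principle. Since $H^s\subset L^\infty$, this function satisfies \eqref{gauss} on $[0,t_0]$. It coincides with $F$ by Proposition \ref{prop_uni}.

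Lemma \ref{lem_dy} with $\theta=2$ now shows that $\jv^nf$ is bounded in $H^k$ on compact subintervals of $(0,\infty)$, for all $k$ and $n$. By the equation, $f\in\mc((0,\infty);H^s)$. The remaining assertions follow from Theorem \ref{thm_2} and Remark \ref{rmk_data}.
\end{proof}

\appendix
\section{Proof of Proposition \ref{prop_lin}}\label{app}
Let $\Phi_t(x,v)=(x+(1-e^{-t})v,\,e^{-t}v)$. Let $K^0_t$ be the centered Gaussian density on $\R^{2d}$ with covariance $\Sigma_t\otimes I_d$, where
\[
\Sigma_t=2\int_0^t\begin{pmatrix}(1-e^{-s})^2&e^{-s}(1-e^{-s})\\e^{-s}(1-e^{-s})&e^{-2s}\end{pmatrix}ds.
\]
Put $K^1_t=((1-e^{-t})\nabla_x+e^{-t}\nabla_v)K^0_t$. Solving the Langevin equation $dX=V\,dt$, $dV=-V\,dt+\sqrt2\,dB$ gives the classical formula for $S_t$. Together with the chain rule it yields
\bq\label{kernel}
S_t\nabla_v^iG=K^i_t*\big(e^{dt}G\circ\Phi_t^{-1}\big),\qquad i=0,1.
\eq

Let $\mathsf q_t(z)=z\cdot(\Sigma_t\otimes I_d)^{-1}z$ for $z=(x,v)$. After the rescaling $(x,v)\mapsto(t^{-3/2}x,t^{-1/2}v)$, the matrix $\Sigma_t$ tends to the positive definite matrix $\big(\begin{smallmatrix}2/3&1\\1&2\end{smallmatrix}\big)$ as $t\to0$. Hence $\mathsf q_t$ is comparable to $|x|^2/t^3+|v|^2/t$ for $0<t\le1$, and
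\bq\label{kbound}
|\nabla^lK^i_t|\le C_l\,t^{-\frac i2-\frac{3l}2-2d}e^{-5\mathsf q_t/12}.
\eq
Composition with $\Phi_t^{-1}$ is bounded on $L^p$, $L^p_\ul$ and $\mc^r$, uniformly for $t\le1$.

By \eqref{kbound}, we have $\|\nabla^lK^i_t\|_{L^1}\le Ct^{-i/2-3l/2}$. Also, if $p'$ is the conjugate exponent of $p$, the sum of the $L^{p'}$ norms of $\nabla^lK^i_t$ over the unit cubes of a lattice is at most $Ct^{-i/2-3l/2-2d/p}$. Using these bounds for $l=0,1$ and interpolating the H\"older norms, we obtain (i) and (ii).

For (iii), let $v=e^{-t}w+\eta$. Since $\theta_t=e^{-2t}\theta+\frac32(1-e^{-2t})$, the Cauchy-Schwarz inequality gives
\[
\frac{|v|^2}{\theta_t}\le\frac{|w|^2}\theta+\frac{2|\eta|^2}{3(1-e^{-2t})}.
\]
The velocity variance of $K^0_t$ is $1-e^{-2t}$, so $|\eta|^2/(1-e^{-2t})\le\mathsf q_t(x,\eta)$ for every $x$. Therefore
\[
m_{\theta_t}(v)\le m_\theta(w)\,e^{\mathsf q_t(x,\eta)/3}.
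\]
By \eqref{kbound}, the $L^1$ norm of $e^{\mathsf q_t/3}\nabla^lK^i_t$ is at most $Ct^{-i/2-3l/2}$. In \eqref{kernel} we place up to $k$ derivatives on $G\circ\Phi_t^{-1}$ and the others on the kernel. Young's inequality, on $\R^d\times\R^d$ or on $\T^d\times\R^d$, gives (iii). \qed

\end{document}
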